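\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{remark}[thm]{REMARK}
\newenvironment{proof}{\par\vspace{5pt}\noindent{\bf Proof.}}
{\hfill\rule{5pt}{5pt}\par\vspace{5pt}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\schlicht}{{\mathcal S}}
\newcommand{\diff}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lop}{{\mathbf L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\centerline{\Large The area theorem with moving branch points}
\smallskip
\centerline{\Large and Kirwan's conjecture for the class $\Sigma$}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
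\end{center}

\section{Introduction}

\noindent{\bf The class $\Sigma$.}
Let $\D$ be the open unit disk, $\T$ its boundary, and $\D_e=\{z:|z|>1\}$.
The class $\Sigma$ consists of the univalent functions
$$g(z)=z+b_0+\sum_{n=1}^{+\infty}b_n\,z^{-n},\qquad z\in\D_e,$$
and the class $\schlicht$ of the univalent functions
$f(z)=z+a_2z^2+\cdots$ in $\D$. Gr\"onwall's area theorem gives
$\sum_n n|b_n|^2\le1$. Hence the {\sl deficit}
$$\eps=1-\re b_1$$
is nonnegative, and it vanishes only for the functions
\begin{equation}
g(z)=z+b_0+\frac1z,
\label{eq-slit}
\end{equation}
which omit a horizontal segment of length $4$.

In $\schlicht$, one function is extremal for all the coefficients, by de
Branges' theorem $|a_n|\le n$ \cite{dB}. Nothing so simple holds in $\Sigma$.
The maximum of $|b_2|$ is $\frac23$, that of $|b_3|$ is $\frac12+e^{-6}$
\cite{GS1}, and the order of decay for large $n$ is governed by the integral
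means spectrum (see \cite{CJ}, \cite{HS}, \cite{BIPS}).
\medskip

\noindent{\bf Kirwan's conjecture.}
W. E. Kirwan proposed the following substitute for the Bieberbach conjecture
(see \cite{LS1}, \cite{Sch}): {\sl for all $g\in\Sigma$,}
\begin{equation}
\re\big(n\,b_1-b_n\big)\le n,\qquad n=2,3,4,\ldots.
\label{eq-kirwan}
\end{equation}
In other words, $-\re b_n\le n\eps$. The area theorem alone gives a bound of
order $\sqrt\eps$, and this is the true order of $\im b_n$. The conjecture
thus asserts a cancellation in the real part, with an exact constant.

The cases $n=2$ and $n=3$ go back to Garabedian and Schiffer \cite{GS1}; see
also \cite{LS2}. The case $n=3$ is one of the ingredients in Zhang's recent
proof of the Zalcman conjecture \cite{Zh}. For functions with real
coefficients, (\ref{eq-kirwan}) comes down to the inequality
$|\sin n\theta|\le n|\sin\theta|$ (compare \cite{SW}). For general $n$, Leung
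and Schober \cite{LS1} showed that $\re(\lambda b_1-b_n)\le\lambda$ holds when
$\lambda$ exceeds a certain large constant depending on $n$. We know of no
earlier proof of (\ref{eq-kirwan}) in the full class for any $n\ge4$.

Here we prove the conjecture for all $n$, in the stronger form
\begin{equation}
|\re b_n|\le n\,(1-\re b_1)-\frac14\bigg\{(n-1)\,|1-b_1|^2+
\sum_{k=2}^{n-1}k(n-k)\,|b_k|^2\bigg\}
\label{eq-strong}
\end{equation}
(Theorem \ref{thm-kirwan}). In particular, (\ref{eq-slit}) gives the only
cases of equality in (\ref{eq-kirwan}).
\medskip

\noindent{\bf Two variables.}
The Grunsky coefficients of $g$ are defined by
\begin{equation}
\log\frac{g(z)-g(\zeta)}{z-\zeta}=-\sum_{m,n=1}^{+\infty}
\gamma_{mn}\,\zeta^{-m}z^{-n},\qquad (z,\zeta)\in\D_e^2.
\label{eq-grunsky}
\end{equation}
They are symmetric, and $\gamma_{1n}=b_n$. For the functions (\ref{eq-slit}),
we have $\gamma_{mn}=\delta_{mn}/n$. It turns out that Kirwan's inequality is
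the first row of an inequality for the whole matrix (Theorem
\ref{thm-grunsky}):
\begin{equation}
\bigg|\re\gamma_{mn}-\frac{\delta_{mn}}{n}\bigg|\le mn\,(1-\re b_1),
\qquad m,n=1,2,3,\ldots.
\label{eq-twovar}
\end{equation}
The constant $mn$ is best possible for every pair $(m,n)$. Restriction to the
diagonal $\zeta=z$ then gives sharp inequalities for all the coefficients of
$\log g'$ and of the Schwarzian derivative.
\medskip

\noindent{\bf Underlying ideas.}
The idea of a moving branch point appears in the work of Hedenmalm and Shimorin \cite{HS} on the
integral means spectrum. They start from Prawitz' form of the area theorem and
let its branch point move, which produces a function of two variables. They
keep the area theorem as an identity, expand it in nonnegative terms, and use
these terms together. At the end of their paper they also consider two branch
points, with no gain for their problem. Area inequalities with square root
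branch points at omitted values occur earlier, in \cite{GS2}.

For Kirwan's problem two moving branch points are the natural choice, since
the extremal segment has two ends. We shrink the omitted set of $g$ to a
point by a L\"owner chain, and compare it at each time with a real segment.
The difficulty is that a segment can be shrunk from either end, in any order,
and all these chains are extremal. No comparison chain that is fixed in
advance can follow them all. We therefore let the ends of the segment move
with the conformal center of the omitted set. This yields an exact formula for
$\re b_n$, whose kernel has branch points at the two ends. The kernel depends
on $g$. However, as a function of two angles it has an expansion with
nonnegative coefficients, so it is dominated term by term by its value in one
extreme position of the segment. In that position, the terms are exactly the
weights of an area identity, and the Cauchy--Schwarz inequality finishes the
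proof.

The Bergman space estimates of \cite{HS} are not used; what we share with that
work is the use of moving branch points and of an area identity. The weights are those of de Branges \cite{dB}, in the
form found by Weinstein \cite{We}, and the calculation in Proposition
\ref{prop-weighted} follows \cite{FP} and \cite{We}. That their positivity
has a group theoretic explanation was shown by Koornwinder \cite{Ko}. The new
steps are the formula of Proposition \ref{prop-repr} and its combination with
the domination in Proposition \ref{prop-dom}. Apart from textbook facts, the
only result we quote is L\"owner's theorem.

\section{Area theorem type identities}\label{sec-area}

\noindent{\bf The area theorem for polynomials.}
Let $g\in\Sigma$, and let $\Phi$ be a polynomial of degree $M\ge1$. We write
\begin{equation}
\Phi(g(z))=\sum_{k\in\Z}c_k\,z^{-k},\qquad z\in\D_e,
\label{eq-ck}
\end{equation}
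so that $c_k=0$ for $k<-M$, and we put
\begin{equation}
d_k=c_k-\overline{c_{-k}}\quad(k\ge1),\qquad
Q(\Phi)=\sum_{k=1}^{M}k\,\Big(|c_{-k}|^2-\re\big(c_k\,c_{-k}\big)\Big).
\label{eq-dQ}
\end{equation}
Let $K=\C\setminus g(\D_e)$. By Green's formula, the difference
$\sum_{k\ge1}k|c_{-k}|^2-\sum_{k\ge1}k|c_k|^2$ equals the area integral of
$|\Phi'|^2/\pi$ over $K$. In our notation, this reads
\begin{equation}
2\,Q(\Phi)=\sum_{k=1}^{+\infty}k\,|d_k|^2+\frac1\pi\int_K|\Phi'|^2\,\diff A.
\label{eq-area}
\end{equation}
In particular, $Q(\Phi)\ge0$. For $\Phi(w)=w$, we have
\begin{equation}
d_1=b_1-1,\qquad d_k=b_k\quad(k\ge2),\qquad Q(\Phi)=\eps.
\label{eq-linear}
\end{equation}

\noindent{\bf A two-variable version.}
We place a logarithmic branch point at $g(\zeta)$, and expand in $\zeta$:
$$\log\frac{g(\zeta)-w}{\zeta}=-\sum_{m=1}^{+\infty}\Phi_m(w)\,\zeta^{-m}.$$
Here $m\Phi_m$ is the Faber polynomial of degree $m$. On putting $w=g(z)$ and
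comparing with (\ref{eq-grunsky}), we find that
\begin{equation}
\Phi_m(g(z))=\frac{z^m}{m}+\sum_{k=1}^{+\infty}\gamma_{mk}\,z^{-k}.
\label{eq-faber}
\end{equation}
We introduce the real symmetric matrix
$$D_{mn}=\frac{\delta_{mn}}{n}-\re\gamma_{mn},\qquad\text{so that}\quad
D_{11}=\eps,\quad D_{1n}=-\re b_n\ \ (n\ge2).$$
For finitely many real numbers $y_m$, (\ref{eq-dQ}) and (\ref{eq-faber}) give
$Q(\sum_m y_m\Phi_m)=\sum_{m,n}D_{mn}y_my_n$. The matrix is therefore positive
semidefinite, which is a form of Grunsky's inequalities. Hence
\begin{equation}
D_{mn}^2\le D_{mm}\,D_{nn}.
\label{eq-psd}
\end{equation}

\noindent{\bf Shrinking the omitted set.}
We use L\"owner's theorem in the following form (see \cite[Chapter 3]{Du} and
\cite{FP}).

\begin{thm}
The single-slit maps are dense in $\schlicht$ in the topology of locally
uniform convergence. For each such map $f$, there are a continuous function
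$\kappa:[0,+\infty[\,\to\T$ and functions $f_t$, with $f_0=f$ and
$e^{-t}f_t\in\schlicht$, such that $f_t(z)$ is continuously differentiable in
$(t,z)$ and
$$\partial_tf_t(z)=z\,f_t'(z)\,\frac{1+\kappa(t)z}{1-\kappa(t)z},
\qquad z\in\D,\ \ t\ge0.$$
\label{thm-loewner}
\end{thm}

Let us call $g$ a {\sl slit function} if $g(z)=1/f(1/z)$ with $f$ a
single-slit map. For the rest of this section, $g$ is a slit function. We put
$$g_t(z)=\frac1{f_t(1/z)}=e^{-t}z+O(1),\qquad
h_t(z)=\Phi(g_t(z))=\sum_{k\in\Z}c_k(t)\,z^{-k}.$$
By the chain rule,
\begin{equation}
\partial_th_t(z)=-z\,h_t'(z)\,\frac{z+\kappa(t)}{z-\kappa(t)},
\qquad z\in\D_e.
\label{eq-pde}
\end{equation}
We form $d_k(t)$ and $Q(t)$ from the numbers $c_k(t)$ as in (\ref{eq-dQ}). A
dot denotes differentiation in $t$, and we often suppress this variable. Let
$$S_k=\sum_{j\le k}j\,c_j\,\kappa^{-j}\quad(k\in\Z),\qquad
T_k=S_k-\overline{S_{-k-1}}\quad(k\ge0).$$
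These are finite sums. We note that $S_0=S_{-1}$, and that $S_k=0$ for $k<-M$.

The growth theorem for $\schlicht$ shows that $g_t=O(e^{-t})$ on the circle
$|z|=2$. Hence $c_k(t)=O(e^{-t})$ for each $k\ne0$. The same bound holds for
each $S_k$ and $T_k$, and, by (\ref{eq-cS}) below, for each $\dot c_k$. This
takes care of the convergence of all integrals in $t$.

\begin{lemma}
We have $|T_0|=|\im\dot c_0|$, and for $k\ge1$,
\begin{equation}
k\,d_k=\kappa^k\big(T_k-T_{k-1}\big),\qquad
\dot d_k=\kappa^k\big(T_k+T_{k-1}\big).
\label{eq-dT}
\end{equation}
\label{lm-T}
\end{lemma}

\begin{proof}
We have $-zh_t'=\sum_kkc_kz^{-k}$ and
$(z+\kappa)/(z-\kappa)=1+2\sum_{j\ge1}\kappa^jz^{-j}$. The definition of $S_k$
and a comparison of coefficients in (\ref{eq-pde}) therefore give
\begin{equation}
k\,c_k=\kappa^k\big(S_k-S_{k-1}\big),\qquad
\dot c_k=\kappa^k\big(S_k+S_{k-1}\big),\qquad k\in\Z.
\label{eq-cS}
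\end{equation}
Replacing $k$ by $-k$ and conjugating, we get
$$k\,\overline{c_{-k}}=\kappa^k\big(\overline{S_{-k-1}}-\overline{S_{-k}}\big),
\qquad \overline{\dot c_{-k}}=
\kappa^k\big(\overline{S_{-k-1}}+\overline{S_{-k}}\big).$$
Subtraction yields (\ref{eq-dT}). Finally, $\dot c_0=2S_0$ and
$T_0=2i\im S_0$.
\end{proof}

The next statement is the usual derivation of Grunsky's inequalities from
L\"owner's equation, written in the form we need.

\begin{prop}
We have
\begin{equation}
Q(\Phi)=\int_0^{+\infty}|T_0|^2\,\diff t,\qquad
\eps=4\int_0^{+\infty}e^{-2t}\,(\im\kappa)^2\,\diff t.
\label{eq-Qint}
\end{equation}
\end{prop}

\begin{proof}
By (\ref{eq-cS}), for $k\ge1$,
$$\frac{\diff}{\diff t}\,k|c_{-k}|^2=2\big(|S_{-k-1}|^2-|S_{-k}|^2\big),\qquad
\frac{\diff}{\diff t}\,k\,c_kc_{-k}=2\big(S_kS_{-k-1}-S_{k-1}S_{-k}\big).$$
We sum over $k=1,\ldots,M$. Both sums telescope, and $S_{-M-1}=0$, so that
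$$\dot Q=-2|S_0|^2+2\re S_0^2=-4(\im S_0)^2=-|T_0|^2.$$
As $Q(t)\to0$ for $t\to+\infty$, the first formula follows. The second is the
case $\Phi(w)=w$, in which $S_0=-e^{-t}\kappa$.
\end{proof}

\section{A kernel with two moving branch points}\label{sec-kernel}

\noindent{\bf Comparison maps.}
Consider real parameters $x,a$ with
\begin{equation}
0<x\le1,\qquad |a|\le2(1-x).
\label{eq-range}
\end{equation}
The segment $[a-2x,a+2x]$ is then contained in $[-2,2]$. Consequently, the
equation
\begin{equation}
x\,\Big(\omega+\frac1\omega\Big)+a=z+\frac1z
\label{eq-omega}
\end{equation}
defines a holomorphic map $\omega:\D_e\to\D_e$. It has real Laurent
coefficients, and $\omega(z)=z/x+O(1)$ at infinity. As a function of
$w=z+1/z$, the kernel
$$\frac1{\omega-1/\omega}=\frac{x}{\sqrt{(w-a)^2-4x^2}}$$
has its branch points at the two ends $a\pm2x$ of the segment.

We fix an integer $n\ge1$. If $H$ is holomorphic in $\D_e$ with at most a pole
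at infinity, we let $\Lop[H]$ be the coefficient of $z^{-n}$ in $H$ minus the
coefficient of $z^n$. The functional $\Lop$ annihilates every polynomial in
$z+1/z$, and hence every polynomial in $\omega+1/\omega$.

Let $U_{n-1}(\cos\theta)=\sin n\theta/\sin\theta$ be the Chebyshev polynomial
of the second kind. We define $u_k=u_k(x,a)$ by
\begin{equation}
U_{n-1}\Big(\frac a2+x\cos\varphi\Big)=\sum_{k\in\Z}u_k\,e^{ik\varphi}.
\label{eq-uk}
\end{equation}
The $u_k$ are real, $u_{-k}=u_k$, and $u_k=0$ for $|k|\ge n$.

\begin{lemma}
$(a)$ For $k\ge1$, we have $\Lop[\omega^{k}]=-\Lop[\omega^{-k}]$. This number
has modulus at most $1$, and it vanishes for $k>n$.

$(b)$ For all $k\in\Z$,
$$\Lop\bigg[\frac{\omega^{-k}}{\omega-1/\omega}\bigg]=x\,u_k.$$
\label{lm-kernel}
\end{lemma}

\begin{proof}
$(a)$ The sum $\omega^k+\omega^{-k}$ is a polynomial in $\omega+1/\omega$. The
function $\omega^{-k}$ is bounded by $1$ in $\D_e$, and it is $O(|z|^{-k})$ at
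infinity.

$(b)$ Put $y=\frac a2+x\cos\varphi$. The expansion of the Poisson kernel,
equation (\ref{eq-omega}), and the generating function of the Chebyshev
polynomials give
$$\sum_{k\in\Z}\frac{\omega^{-|k|}}{\omega-1/\omega}\,e^{ik\varphi}
=\frac1{\omega+1/\omega-2\cos\varphi}=\frac{x}{z+1/z-2y}
=x\sum_{j=1}^{+\infty}U_{j-1}(y)\,z^{-j}.$$
We apply $\Lop$ and compare Fourier coefficients. This proves the assertion
for $k\ge0$. It extends to negative indices because
$(\omega^k-\omega^{-k})/(\omega-1/\omega)$ is a polynomial in
$\omega+1/\omega$.
\end{proof}

\noindent{\bf Expansion in two angles.}
The extreme position $a=2(1-x)$, in which the segment ends at the point $2$,
gives Weinstein's functions
$$\Lambda_k(x)=u_k\big(x,2(1-x)\big).$$
They dominate the kernel in every other position.

\begin{prop}
For all $(x,a)$ as in $(\ref{eq-range})$,
$$|u_k(x,a)|\le\Lambda_k(x)\quad(k\in\Z),\qquad
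\Lambda_0(x)+2\sum_{k=1}^{n-1}\Lambda_k(x)=n.$$
\label{prop-dom}
\end{prop}

\begin{proof}
Let $N=n-1$, and let $\pi$ be the unitary representation of ${\rm SU}(2)$ on
the homogeneous polynomials of degree $N$ in two variables. We use the
orthonormal basis of normalized monomials. Consider the matrices
$$E_\alpha=\begin{pmatrix}e^{i\alpha}&0\\0&e^{-i\alpha}\end{pmatrix},\qquad
R=\begin{pmatrix}\sqrt{1-x}&-\sqrt x\\ \sqrt x&\sqrt{1-x}\end{pmatrix}.$$
The operator $\pi(E_\alpha)$ is diagonal, with entries $e^{i(2j-N)\alpha}$,
$j=0,\ldots,N$. Every $A\in{\rm SU}(2)$ is conjugate to some $E_\alpha$, and so
$\tr\pi(A)=U_N(\frac12\tr A)$. We take $A=E_\alpha RE_\beta R^{-1}$, for which
$$\tfrac12\tr A=x\cos(\alpha-\beta)+(1-x)\cos(\alpha+\beta).$$
Let $r_{jl}$ be the entries of the unitary matrix $\pi(R)$. Then
$$\tr\pi(A)=\sum_{j,l=0}^N|r_{jl}|^2\,e^{i(2j-N)\alpha+i(2l-N)\beta}.$$
With $\varphi=\alpha-\beta$ and $\psi=\alpha+\beta$, we arrive at
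\begin{equation}
U_{N}\big(x\cos\varphi+(1-x)\cos\psi\big)=
\sum_{j,l=0}^N|r_{jl}|^2\,e^{i(j-l)\varphi}\,e^{i(j+l-N)\psi}.
\label{eq-torus}
\end{equation}
By (\ref{eq-range}), we may choose a real $\psi$ with $a=2(1-x)\cos\psi$. Then
$$|u_k(x,a)|=\bigg|\sum_{j-l=k}|r_{jl}|^2\,e^{i(j+l-N)\psi}\bigg|
\le\sum_{j-l=k}|r_{jl}|^2=\Lambda_k(x),$$
since $\Lambda_k$ corresponds to $\psi=0$. Finally,
$\sum_{k\in\Z}\Lambda_k=U_{n-1}(1)=n$.
\end{proof}

\noindent{\bf The weights.}
From now on $x=e^{-t}$, and we regard $\Lambda_k$ as a function of $t$. For
$k\ge0$, we put
$$\rho_k=2\sum_{l>k}\Lambda_l,\qquad \eta_k=\Lambda_k+\rho_k.$$
By Proposition \ref{prop-dom}, $0\le\eta_k\le n$ and $\rho_0=n-\Lambda_0$. The
following lemma is well known from the proof of the Bieberbach conjecture.

\begin{lemma}
For $0\le k\le n$, we have $\eta_k(0)=n-k$ and $\dot\eta_k=-k\Lambda_k$.
\label{lm-eta}
\end{lemma}

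\begin{proof}
We have $\eta_k-\eta_{k+1}=\Lambda_k+\Lambda_{k+1}$, and $\eta_n=\Lambda_n=0$.
Since $U_{n-1}(\cos\varphi)=\sum_{j=0}^{n-1}e^{i(n-1-2j)\varphi}$, the sum
$\Lambda_k+\Lambda_{k+1}$ equals $1$ at $t=0$ for $0\le k\le n-1$. This gives
the first assertion. The function $W=U_{n-1}(1-e^{-t}+e^{-t}\cos\varphi)$
satisfies
$$(1+e^{i\varphi})\,\partial_tW=i\,(e^{i\varphi}-1)\,\partial_\varphi W.$$
Comparing the coefficients of $e^{i(k+1)\varphi}$, we get
$$\dot\eta_k-\dot\eta_{k+1}=\dot\Lambda_k+\dot\Lambda_{k+1}
=-k\Lambda_k+(k+1)\Lambda_{k+1}.$$
The second assertion follows by downward induction from $k=n$.
\end{proof}

\section{The main inequality}\label{sec-main}

\noindent{\bf Moving the branch points.}
Let $g$ be a slit function, with the notation of Section \ref{sec-area}. We
move the segment according to
\begin{equation}
x(t)=e^{-t},\qquad a(t)=-2\int_0^te^{-s}\re\kappa(s)\,\diff s.
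\label{eq-motion}
\end{equation}
Condition (\ref{eq-range}) holds for all $t\ge0$. Geometrically, $a(t)$ is the
horizontal displacement of the constant term of $g_t$, that is, of the
conformal center of the omitted set. We write $\omega_t$ and $u_k=u_k(t)$ for
the corresponding objects from Section \ref{sec-kernel}. Note that
$\omega_0(z)=z$.

\begin{prop}
We have
$$\re d_n(0)=2\int_0^{+\infty}e^{-t}\,\im\kappa\,
\bigg\{u_0\im\dot c_0+\sum_{k=1}^{n-1}u_k\im\dot d_k\bigg\}\,\diff t.$$
\label{prop-repr}
\end{prop}

\begin{proof}
We differentiate (\ref{eq-omega}) in $t$, using $\dot x=-x$ and
$\dot a=-2x\re\kappa$. With $\omega=\omega_t(z)$, the result is
$$\dot\omega=\omega\,\frac{\omega^2+2\omega\re\kappa+1}{\omega^2-1}.$$
For $|\kappa|=1$, we have the identity
\begin{equation}
\frac{\omega+\kappa}{\omega-\kappa}
-\frac{\omega^2+2\omega\re\kappa+1}{\omega^2-1}
=\frac{2i\im\kappa}{\omega-1/\omega}\,\,\frac{\omega+\kappa}{\omega-\kappa}.
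\label{eq-key}
\end{equation}
Indeed, over the common denominator $(\omega-\kappa)(\omega^2-1)$, the
numerator on the left is
$2(\kappa-\re\kappa)\,\omega^2+2(\kappa\re\kappa-1)\,\omega$, and this equals
$2i\im\kappa\cdot\omega(\omega+\kappa)$. From (\ref{eq-pde}) and
(\ref{eq-key}), we obtain
\begin{align*}
\frac{\diff}{\diff t}\,h_t(\omega_t(z))
&=-\omega\,h_t'(\omega)\,\bigg\{\frac{\omega+\kappa}{\omega-\kappa}
-\frac{\omega^2+2\omega\re\kappa+1}{\omega^2-1}\bigg\}\\
&=2i\im\kappa\,\,\frac{(\partial_th_t)(\omega)}{\omega-1/\omega}
=2i\im\kappa\,\sum_{k\in\Z}\dot c_k\,\frac{\omega^{-k}}{\omega-1/\omega}.
\end{align*}
The series converges locally uniformly in $z\in\D_e$. The functional $\Lop$ is
an integral over the circle $|z|=2$, so it may be applied term by term, and it
commutes with $\diff/\diff t$. By Lemma \ref{lm-kernel}$(b)$,
$$\frac{\diff}{\diff t}\,\Lop[h_t\circ\omega_t]
=2i\,e^{-t}\,\im\kappa\,\sum_{|k|<n}u_k\,\dot c_k.$$
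Since $u_k=u_{-k}$ is real and $\im(\dot c_k+\dot c_{-k})=\im\dot d_k$, it
follows that
\begin{equation}
\frac{\diff}{\diff t}\,\re\Lop[h_t\circ\omega_t]=-2\,e^{-t}\,\im\kappa\,
\bigg\{u_0\im\dot c_0+\sum_{k=1}^{n-1}u_k\im\dot d_k\bigg\}.
\label{eq-deriv}
\end{equation}
At $t=0$, we have $\re\Lop[h_0\circ\omega_0]=\re(c_n-c_{-n})=\re d_n(0)$. On
the other hand, Lemma \ref{lm-kernel}$(a)$ shows that
$$\big|\Lop[h_t\circ\omega_t]\big|\le\sum_{k=1}^n|c_k(t)-c_{-k}(t)|\to0
\quad\text{as}\quad t\to+\infty.$$
It remains to integrate (\ref{eq-deriv}).
\end{proof}

\noindent{\bf A weighted area identity.}
The terms in Proposition \ref{prop-repr} are measured exactly by the weights
$\Lambda_k$.

\begin{prop}
We have
$$\int_0^{+\infty}\bigg\{\Lambda_0\,|T_0|^2+
\frac12\sum_{k=1}^{n-1}\Lambda_k\,|\dot d_k|^2\bigg\}\,\diff t
=n\,Q(\Phi)-\frac12\sum_{k=1}^{n-1}k(n-k)\,|d_k(0)|^2.$$
\label{prop-weighted}
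\end{prop}

\begin{proof}
Let $V(t)=\sum_{k=1}^{n-1}\eta_k\,k\,|d_k|^2$. From (\ref{eq-dT}) and the
parallelogram law, we get
$$\frac{\diff}{\diff t}\,k|d_k|^2=2\big(|T_k|^2-|T_{k-1}|^2\big),\qquad
k^2|d_k|^2=2|T_k|^2+2|T_{k-1}|^2-|\dot d_k|^2.$$
Together with Lemma \ref{lm-eta}, this gives
$$\dot V=\sum_{k=1}^{n-1}\Lambda_k|\dot d_k|^2+2\sum_{k=1}^{n-1}
\Big\{(\eta_k-\Lambda_k)\,|T_k|^2-(\eta_k+\Lambda_k)\,|T_{k-1}|^2\Big\}.$$
Here $\eta_k-\Lambda_k=\rho_k$ and $\eta_k+\Lambda_k=\rho_{k-1}$, so the last
sum telescopes. As $\rho_{n-1}=0$ and $\rho_0=n-\Lambda_0$, we are left with
$$\frac12\,\dot V=\Lambda_0|T_0|^2+\frac12\sum_{k=1}^{n-1}\Lambda_k|\dot d_k|^2
-n\,|T_0|^2.$$
We integrate over $[0,+\infty[$, using (\ref{eq-Qint}), the initial values
$\eta_k(0)=n-k$, and the fact that $V(t)\to0$ as $t\to+\infty$.
\end{proof}

We can now put the pieces together.

\begin{thm}
Let $g\in\Sigma$, let $\Phi$ be a nonconstant polynomial, and let $d_k$ and
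$Q(\Phi)$ be given by $(\ref{eq-ck})$ and $(\ref{eq-dQ})$. Then, for
$n=1,2,3,\ldots$,
\begin{equation}
(\re d_n)^2\le n\,(1-\re b_1)\,\bigg\{n\,Q(\Phi)-
\frac12\sum_{k=1}^{n-1}k(n-k)\,|d_k|^2\bigg\}.
\label{eq-main}
\end{equation}
\label{thm-main}
\end{thm}

\begin{proof}
Suppose first that $g$ is a slit function, and put
$\sigma(t)=2e^{-t}|\im\kappa(t)|$. By Propositions \ref{prop-repr} and
\ref{prop-dom} and Lemma \ref{lm-T},
$$|\re d_n(0)|\le\int_0^{+\infty}\bigg\{\Lambda_0\,\sigma\,|T_0|+
\sum_{k=1}^{n-1}2\Lambda_k\,\sigma\,\frac{|\dot d_k|}{2}\bigg\}\,\diff t.$$
We apply the Cauchy--Schwarz inequality with the nonnegative weights
$\Lambda_0,2\Lambda_1,\ldots,2\Lambda_{n-1}$, whose sum is $n$ at every time:
$$(\re d_n(0))^2\le n\int_0^{+\infty}\sigma^2\,\diff t\,\times
\int_0^{+\infty}\bigg\{\Lambda_0|T_0|^2+
\frac12\sum_{k=1}^{n-1}\Lambda_k|\dot d_k|^2\bigg\}\,\diff t.$$
The first integral equals $\eps$, by (\ref{eq-Qint}). The second is evaluated
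in Proposition \ref{prop-weighted}. This proves (\ref{eq-main}) for slit
functions.

Now let $g\in\Sigma$ be arbitrary, and pick a value $v$ omitted by $g$.
Replacing $g$ by $g-v$ and $\Phi(w)$ by $\Phi(w+v)$ changes neither side of
(\ref{eq-main}). We may thus assume that $g(z)=1/f(1/z)$ with $f\in\schlicht$.
For fixed $\Phi$, both sides are continuous functions of finitely many Taylor
coefficients of $f$. The general case therefore follows from the density
statement in Theorem \ref{thm-loewner}.
\end{proof}

\section{Estimates of the coefficients}

\noindent{\bf The first row.}
The simplest choice of $\Phi$ settles Kirwan's conjecture.

\begin{thm}
For all $g\in\Sigma$ and $n\ge2$, the inequality $(\ref{eq-strong})$ holds. In
particular,
$$\re\big(n\,b_1-b_n\big)\le n,$$
with equality if and only if $g(z)=z+b_0+1/z$.
\label{thm-kirwan}
\end{thm}

\begin{proof}
Let $Y$ denote the expression in braces in (\ref{eq-strong}). By
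(\ref{eq-linear}), Theorem \ref{thm-main} with $\Phi(w)=w$ gives
$$(\re b_n)^2\le n\eps\,\big(n\eps-\tfrac12Y\big)\le
\big(n\eps-\tfrac14Y\big)^2.$$
By (\ref{eq-area}), $Y\le2n\eps$, so that $n\eps-\frac14Y\ge0$. Taking square
roots, we obtain (\ref{eq-strong}). If $\re(nb_1-b_n)=n$, then
$|\re b_n|=n\eps$, and (\ref{eq-strong}) forces $Y=0$. Hence $b_1=1$, and the
area theorem shows that $g$ has the form (\ref{eq-slit}). The converse is
clear.
\end{proof}

\noindent{\bf The whole matrix.}
Next, we apply the main inequality to the Faber polynomials.

\begin{thm}
For all $g\in\Sigma$ and $m,n\ge1$,
$$\bigg|\re\gamma_{mn}-\frac{\delta_{mn}}{n}\bigg|\le mn\,(1-\re b_1).$$
If $m\ne n$, equality holds only for $g(z)=z+b_0+1/z$.
\label{thm-grunsky}
\end{thm}

\begin{proof}
For $\Phi=\Phi_n$, (\ref{eq-faber}) gives $Q(\Phi)=D_{nn}$,
$\re d_n=-D_{nn}$, and $d_k=\gamma_{nk}$ for $k<n$. Thus (\ref{eq-main})
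becomes
\begin{equation}
D_{nn}^2\le n\eps\,\bigg\{n\,D_{nn}-
\frac12\sum_{k=1}^{n-1}k(n-k)\,|\gamma_{nk}|^2\bigg\}.
\label{eq-diag}
\end{equation}
It follows that $D_{nn}\le n^2\eps$. By (\ref{eq-psd}), we then have
$|D_{mn}|\le mn\,\eps$.

Suppose that equality holds for some $m<n$, and that $\eps>0$. By
(\ref{eq-psd}) again, $D_{nn}=n^2\eps$. Then (\ref{eq-diag}) forces
$\gamma_{nm}=0$, so that $D_{mn}=0$, a contradiction. Hence $\eps=0$.
\end{proof}

\noindent{\bf Sharpness.}
One family of functions shows that all the constants are best possible. It is
obtained by attaching a short slit to the extremal segment near one end.

\begin{prop}
Fix $\vartheta$ with $0<\vartheta<\pi$. There are functions $g^\tau\in\Sigma$,
$\tau>0$, such that for each pair $m,n\ge1$,
$$D_{mn}=4\tau\,\sin m\vartheta\,\sin n\vartheta+O(\tau^2)\quad\text{as}\quad
\tau\to0^+.$$
Consequently, the constant $mn$ in Theorem \ref{thm-grunsky} cannot be
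lowered. For $n\ge2$ and real $\lambda$, the inequality
$\re(\lambda b_1-b_n)\le\lambda$ holds throughout $\Sigma$ if and only if
$\lambda\ge n$.
\label{prop-sharp}
\end{prop}

\begin{proof}
Let $\kappa=e^{i\vartheta}$, and define the univalent map
$p=p_\tau:\D_e\to\D_e$ by
$$\frac{(p+\kappa)^2}{p}=e^\tau\,\frac{(z+\kappa)^2}{z}.$$
It depends smoothly on $\tau\ge0$, with $p_0(z)=z$ and
$\partial_\tau p=p\,(p+\kappa)/(p-\kappa)$. The function
$g^\tau=e^{-\tau}(p+1/p)$ belongs to $\Sigma$, and
$$\log\frac{g^\tau(z)-g^\tau(\zeta)}{z-\zeta}=-\tau+
\log\frac{p(z)-p(\zeta)}{z-\zeta}+\log\bigg(1-\frac1{p(z)p(\zeta)}\bigg).$$
The derivative of this expression at $\tau=0$ is
$$-\frac{2\kappa^2}{(z-\kappa)(\zeta-\kappa)}+
\frac{2(z\zeta-\kappa^2)}{(z\zeta-1)(z-\kappa)(\zeta-\kappa)}
=\frac{2(1-\kappa^2)\,z\zeta}{(z\zeta-1)(z-\kappa)(\zeta-\kappa)}.$$
The coefficient of $\zeta^{-m}z^{-n}$ on the right is
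$$2(1-\kappa^2)\sum_{j=0}^{\min\{m,n\}-1}\kappa^{m+n-2-2j}
=2\big(\kappa^{|m-n|}-\kappa^{m+n}\big),$$
whose real part is $4\sin m\vartheta\sin n\vartheta$. Since $D_{mn}=0$ for
$\tau=0$, the asymptotic formula follows. If we let first $\tau$ and then
$\vartheta$ tend to $0$, the quotient $D_{mn}/D_{11}$ tends to $mn$. For the
last assertion, note that the inequality says $D_{1n}\le\lambda D_{11}$.
\end{proof}

\noindent{\bf Restriction to the diagonal.}
We finally put $\zeta=z$ in the kernel (\ref{eq-grunsky}) and in its mixed
derivative. Let $\{f,z\}$ denote the Schwarzian derivative of $f$.

\begin{cor}
For $g\in\Sigma$ and $f\in\schlicht$, write
$$\log\frac{g'(z)}{1-z^{-2}}=\sum_{N=2}^{+\infty}\alpha_N\,z^{-N},\qquad
\frac16\,\{f,z\}+\frac1{(1-z^2)^2}=\sum_{N=2}^{+\infty}\beta_N\,z^{N-2}.$$
Then, for all $N\ge2$,
$$|\re\alpha_N|\le\frac{N^3-N}{6}\,\re\alpha_2,\qquad
|\re\beta_N|\le\frac{N^5-N}{30}\,\re\beta_2,$$
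and the constants are best possible.
\end{cor}

\begin{proof}
Setting $\zeta=z$ in (\ref{eq-grunsky}), we get
$\re\alpha_N=\sum_{m+n=N}D_{mn}$. If $g(z)=1/f(1/z)$, then (\ref{eq-grunsky})
gives
$$\partial_z\partial_\zeta\log\frac{f(z)-f(\zeta)}{z-\zeta}
=-\sum_{m,n=1}^{+\infty}mn\,\gamma_{mn}\,\zeta^{m-1}z^{n-1},
\qquad (z,\zeta)\in\D^2.$$
On the diagonal, the left hand side equals $\frac16\{f,z\}$. Hence
$\re\beta_N=\sum_{m+n=N}mn\,D_{mn}$. The inequalities now follow from Theorem
\ref{thm-grunsky}, because
$$\sum_{m+n=N}mn=\frac{N^3-N}{6},\qquad
\sum_{m+n=N}m^2n^2=\frac{N^5-N}{30}.$$
They are sharp by Proposition \ref{prop-sharp}; in the second case, we take
$f(z)=1/(g^\tau(1/z)-v)$, where $v$ is a value omitted by $g^\tau$.
\end{proof}

\section{Ways to extend the method}

\noindent{\bf Moving the pole.}
The point at infinity may be moved as well, by the M\"obius transformation
used in \cite{HS}. For $f\in\schlicht$ and $w\in\D$, write
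$$\frac{(1-|w|^2)\,f'(w)}{f\big(\frac{\zeta+w}{1+\bar w\zeta}\big)-f(w)}
=\frac1\zeta+\sum_{n=0}^{+\infty}B_n(w)\,\zeta^n,\qquad \zeta\in\D.$$
As a function of $1/\zeta$, this belongs to $\Sigma$, and
$B_1(w)=-\frac16(1-|w|^2)^2\{f,w\}$. Theorem \ref{thm-kirwan}, applied to its
rotations, gives
$$\big|\re\big(\mu^{n+1}B_n(w)\big)\big|\le
n\,\Big(1+\frac16\,(1-|w|^2)^2\re\big(\mu^2\{f,w\}\big)\Big),
\qquad \mu\in\T,\ \ n\ge2.$$
Thus, at every point and in every direction, the deficit in the
Kraus--Nehari estimate for the Schwarzian derivative controls all the higher
invariants $B_n$.
\medskip

\noindent{\bf The opposite sign.}
For even $n$, the substitution $g(z)\mapsto-g(-z)$ shows that the bound
$\re b_n\le n\eps$ is also sharp. For odd $n$, it need not be. For instance,
$\gamma_{22}=b_3+\frac12b_1^2$, and so $D_{22}\ge0$ implies that
$\re b_3\le1-(\re b_1)^2\le2\eps$, as noted in \cite{Zh}. We have not
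determined the best constant for this sign when $n$ is odd. Proposition
\ref{prop-dom} discards the phases in (\ref{eq-torus}), and a sharper result
would have to use them.
\medskip

\noindent{\bf Fractional powers.}
Equation (\ref{eq-pde}) also holds for the powers $g_t^\theta$ that occur in
Prawitz' theorem. However, the definition of $d_k$ pairs the exponents $k$ and
$-k$, and such a pairing exists only when $2\theta$ is an integer. We do not
know whether Theorem \ref{thm-main} has a counterpart for general $\theta$.

\end{document}
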